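# The inviscid limit of viscous traveling water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leoni and Tice constructed traveling waves for the free boundary Navier–Stokes equations and asked whether vanishing viscosity selects among the many inviscid water waves. We answer this for two-dimensional periodic waves without stagnation over a no-slip bed, with no restriction on the amplitude. Every limit of pressure-driven viscous waves has constant vorticity, given by an explicit integral over the free surface. In particular, no nontrivial irrotational wave is such a limit. In water at least half a wavelength deep the condition is also sufficient, and the approximating waves are sustained by a pressure that tends to zero. The selected gravity waves include a continuum that runs from the flat state to crest stagnation.

## 1. Introduction

### 1.1. The problem

Fix gravity $g>0$ and surface tension $\sigma\ge0$. Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. For a smooth $\eta:\mathbb T\to(0,\infty)$ put
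$$\Omega=\Omega_\eta=\{0<y<\eta(x)\},\qquad B=\{y=0\},\qquad S=\{y=\eta(x)\}.$$
On $S$, let $\mathbf n$ be the outer unit normal, $\mathbf t$ the rightward unit tangent and $\ell$ arclength. Put $\theta=\arctan\eta'$ and $\kappa=-d\theta/d\ell$.

A **viscous wave** with viscosity $\nu>0$ is a smooth periodic solution of
$$
\begin{cases}
\mathbf u\cdot\nabla\mathbf u+\nabla p=\nu\Delta\mathbf u,\quad \operatorname{div}\mathbf u=0&\text{in }\Omega,\\
\mathbf u=(c,0)&\text{on }B,\\
\mathbf u\cdot\mathbf n=0,\quad (pI-\nu\mathbb D\mathbf u)\mathbf n=(g\eta+\sigma\kappa+\varphi)\mathbf n-\nu\tau\mathbf t&\text{on }S,
\end{cases}\tag{1.1}
$$
where $\mathbb D\mathbf u=\nabla\mathbf u+\nabla\mathbf u^{T}$. This is the system of Leoni and Tice [LT], written in the frame of a wave moving to the left with speed $c$. Here $p$ is the pressure plus $gy$, $\varphi(x)$ is an applied surface pressure, and the constant $\nu\tau$ is an applied tangential stress. Without forcing there are no nontrivial waves, by the energy identity. We call the wave **pressure-driven** if $\tau=0$. Its stream function is defined by $\mathbf u=(u,v)=(\psi_y,-\psi_x)$ and $\psi|_B=0$.

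A **regular flow** is a pair $(\eta,\Psi)$ with $\Psi\in C^\infty(\overline\Omega)$, $\Psi=0$ on $B$, $\Psi$ equal to a constant $m$ on $S$, and $\Psi_y>0$ in $\overline\Omega$. We write
$$\mathbf U=(U,V)=(\Psi_y,-\Psi_x),\qquad Q=\partial_{\mathbf n}\Psi|_S,\qquad Q_B=U|_B.$$
Its vorticity is $\Delta\Psi$. It is an **Euler wave** if $\mathbf U\cdot\nabla\mathbf U+\nabla P=0$ for some $P$ with $P=g\eta+\sigma\kappa$ on $S$. Euler waves exist with an essentially arbitrary distribution of vorticity over the streamlines [CS].

A regular flow is the **limit** of viscous waves with $\nu_j\to0$ if $\eta_j\to\eta$ uniformly, $\sup_j\|\eta_j\|_{C^2}<\infty$, and $\mathbf u_j\to\mathbf U$ locally uniformly in $\Omega$.

Leoni and Tice [LT, §1.1] proposed that vanishing viscosity "could lead to a selection mechanism for physically relevant inviscid solutions". We show that the mechanism is governed by the number
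$$\mathcal R=\frac{4\int_S(g\,\theta\sin\theta+\sigma\kappa^2)\,d\ell}{\int_SQ\,d\ell},\tag{1.2}$$
which is positive unless the surface is flat.

### 1.2. Results

**Theorem A (classification).** *An Euler wave with $\min\eta\ge\pi$ is a limit of pressure-driven viscous waves if and only if its vorticity is identically $-\mathcal R$. In that case approximating waves exist for all small $\nu$, their speeds converge, and their applied pressures tend to zero.*

There is no smallness, symmetry or nondegeneracy assumption. Theorem A follows from the next two theorems, which hold in any depth.

**Theorem B (selection).** *If an Euler wave is the limit of viscous waves with $\tau_j\to\tau$, then $\Delta\Psi\equiv\tau-\mathcal R$.*

For the converse we must describe the boundary layer at the bed, across which the velocity changes by order one. A **Prandtl layer** over $Q_B$ is a number $c>0$ together with a smooth function $W$ on $\mathbb T\times[0,\infty)$, decaying exponentially with all its derivatives, such that
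$$W_x=\hat u\,W_{zz},\qquad \hat u=\sqrt{Q_B^2+W}>0,\qquad W(x,0)=c^2-Q_B(x)^2.\tag{1.3}$$
This is Prandtl's equation in von Mises variables. The following condition prevents separation:
$$\max Q_B<\sqrt2\,\min Q_B.\tag{1.4}$$

**Theorem C (realization).** *Let $(\eta,\Psi)$ be an Euler wave with constant vorticity $\omega_0$ that satisfies (1.4). Put $\tau=\omega_0+\mathcal R$. There is exactly one Prandtl layer $(c,W)$ over $Q_B$. For all small $\nu$ there are viscous waves with $\eta_\nu\le\eta$ such that, as $\nu\to0$,*
$$\eta_\nu\to\eta\ \text{ in }C^\infty,\qquad c_\nu\to c,\qquad\tau_\nu\to\tau,\qquad\varphi_\nu\to0\ \text{ in }C^\gamma(\mathbb T)\ \text{ for all }\gamma<1,$$
$$\sup_{\Omega_{\eta_\nu}}\Big|\mathbf u_\nu-\mathbf U-\big(\hat u(x,\psi_\nu/\sqrt\nu)-Q_B(x)\big)e_1\Big|\to0.\tag{1.5}$$
*If $\tau=0$, the waves can be taken pressure-driven. Condition (1.4) holds automatically if $\omega_0\le0$ and $\min\eta\ge\pi$.*

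Thus a classical irrotational Stokes wave is never a limit of pressure-driven waves. If $\min\eta\ge\pi$, it is a limit once a tangential stress $\nu(\mathcal R+o(1))$ is applied against the direction of propagation.

**Theorem D (the selected waves approach stagnation).** *Let $\sigma=0$ and $d>0$. There is a connected set of Euler waves with vorticity $-\mathcal R$, containing a uniform flow, with the following properties. Each profile is even, nonincreasing on $[0,\pi]$, and has $\eta(\pi)=d$. The minimum of $U$ is attained at the crest. The number $F=(\min U)^2/g$ takes every value in $(0,\tanh d)$ at a nonflat wave, and $\min U/\max|\mathbf U|\to0$ as $F\to0$.*

For $d\ge\pi$, Theorems A and D give Navier–Stokes gravity waves arbitrarily close to crest stagnation, sustained by arbitrarily small pressures.

### 1.3. Previous work

*Viscous waves.* Small waves at fixed viscosity were constructed in [LT] and, in the periodic case, in [KT]. Banihashemi and Nguyen [BN] obtained large periodic waves with surface tension, small speed and large pressure. On an incline, Stevenson and Tice [ST2] constructed bores, and Abraham and Wheeler [AW] constructed global branches of roll waves. Vanishing viscosity was studied for traveling waves of a shallow water model in [ST1], and for the free surface initial value problem on short time intervals in [MR]. We know of no earlier result that connects traveling waves of the Navier–Stokes and Euler equations.

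*Steady inviscid limits.* Constancy of the limiting vorticity on closed streamlines is the Prandtl–Batchelor principle [Ba]. Gui, Xie and Xu [GXX] proved it in general fixed domains, assuming convergence in $L^\infty_{\rm loc}\cap H^1_{\rm loc}$. This does not determine the constant. The constructions of such limits with a boundary layer that we know of concern discs, annuli and flat channels [FGLT, FPZ, JT, CWW], where the limit is a circular or parallel flow.

For a nonconstant outer speed, Drivas, Iyer and Nguyen [DIN] constructed the periodic Prandtl layer when the velocity mismatch is small. They conjectured the corresponding Navier–Stokes limit in simply connected domains. Lemma 3 and Propositions 4 and 5 below prove the analogous statement in a wave-shaped channel, with (1.4) in place of smallness.

*The value of the vorticity.* Longuet-Higgins [LH] predicted, by formal boundary layer theory, that a wave induces a mean vorticity independent of $\nu$. Theorem B is an exact and rigorous form of that prediction. For $\eta\approx d+a\cos x$ it gives his value $\mathcal R\approx2a^2c\coth d$.

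### 1.4. Scope and method

We treat periodic waves in two dimensions. The small pressure $\varphi_\nu$ is produced by the construction and is not prescribed. We do not claim that (1.4) is necessary.

The proof uses neither a matched expansion nor a linear stability estimate. Lemma 1 shows that the vorticity is exponentially close to a constant outside layers of width $\sqrt\nu$. Proposition 4 gives compactness in the bed layer by testing the equation with $\nabla^\perp(v/u)$, a nonlinear version of the positivity estimate of Guo and Nguyen [GN]. Existence then follows from degree theory. We use standard $L^p$, Schauder and De Giorgi–Nash–Moser estimates, including those of [ADN] for the Stokes and biharmonic problems.

## 2. Identities

Write $\varepsilon=\sqrt\nu$, $\nabla^\perp=(-\partial_y,\partial_x)$, $\omega=\Delta\psi=u_y-v_x$, and $q=\mathbf u\cdot\mathbf t=\partial_{\mathbf n}\psi$ on $S$. Norms without a subscript are $L^2$ norms.

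Since $\partial_\ell\mathbf t=-\kappa\mathbf n$, the stress condition in (1.1) is equivalent to
$$\omega=2\kappa q+\tau,\qquad\varphi=p+2\nu\,\partial_\ell q-g\eta-\sigma\kappa\qquad\text{on }S.\tag{2.1}$$
In the fluid, $\Delta\mathbf u=-\nabla^\perp\omega$ and
$$\mathbf u\cdot\nabla\omega=\nu\Delta\omega,\qquad\mathbf u\cdot\nabla\big(p+\tfrac12|\mathbf u|^2\big)=\nu\nabla\psi\cdot\nabla\omega.\tag{2.2}$$
Let $D$ be the region between two periodic streamlines. The field $\chi(\psi)\mathbf u$ is divergence free and tangent to $\partial D$, and $p$ is periodic. Hence for every continuous $\chi$,
$$\int_D\chi(\psi)\,\nabla\psi\cdot\nabla\omega=0.\tag{2.3}$$
Where $u>0$, the slope $b=v/u$ of any divergence free field satisfies
$$\mathbf u\cdot\nabla\mathbf u=u^2\nabla^\perp b,\qquad\operatorname{div}(u^2\nabla b)=-\mathbf u\cdot\nabla\omega.\tag{2.4}$$

Now let $\Delta\Psi=\omega_0$ be constant, with $\Psi$ constant on $B$ and on $S$. Then $\Delta\mathbf U=0$, and the Euler equations hold with $P=\omega_0\Psi-\frac12|\mathbf U|^2+\text{const}$. One computes
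$$\Delta P=2\det\nabla^2\Psi,\qquad\partial_{\mathbf n}P=\kappa Q^2\ \text{ on }S,\qquad P_y=0\ \text{ on }B.\tag{2.5}$$
Also $\frac12|\mathbb D\mathbf U|^2=\omega_0^2-4\det\nabla^2\Psi$. Integration gives
$$\omega_0\int_SQ\,d\ell-2\int_S\kappa Q^2\,d\ell=\frac12\int_\Omega|\mathbb D\mathbf U|^2+\omega_0\int_BU\,dx.\tag{2.6}$$

## 3. A quantitative Prandtl–Batchelor estimate

**Lemma 1.** *Let $D=\{s_0\le\psi\le s_1\}$ be the region between two streamlines of a viscous wave, both graphs over $\mathbb T$. Suppose $u\ge1/M$ and $|\mathbf u|\le M$ in $D$. Put $D_h=\{s_0+h<\psi<s_1-h\}$. For small $\varepsilon$ there is a constant $\omega_*$, with $|\omega_*|\le C$, such that*
$$\int_{D_{L\varepsilon}}\big(|\omega-\omega_*|^2+\varepsilon^2|\nabla\omega|^2\big)\le C\varepsilon^{-1}e^{-\mu L}\qquad(L\ge1).\tag{3.1}$$
*The constants $C,\mu>0$ and the threshold for $\varepsilon$ depend only on $M$ and on positive upper and lower bounds for $s_1-s_0$.*

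*Proof.* The coordinates $(x,s)$, $s=\psi$, are uniformly bi-Lipschitz, and $dx\,ds=u\,dx\,dy$. Let $\bar\omega(s)$ be the mean of $\omega$ in $x$ at fixed $s$, and let $\tilde\omega=\omega-\bar\omega$.

Let $\chi=\chi(\psi)$ be Lipschitz and vanish on $\partial D$. Test both $\Delta\psi=\omega$ and the vorticity equation with $\chi^2\omega$. By (2.3),
$$\int\chi^2\omega^2=-2\int\chi\chi'\omega|\nabla\psi|^2,\qquad\int\chi^2|\nabla\omega|^2=-2\int\chi\chi'\,\tilde\omega\,\nabla\psi\cdot\nabla\omega.$$
Therefore
$$\|\chi\omega\|\le C\|\chi'\|,\qquad\|\chi\nabla\omega\|\le C\|\chi'\tilde\omega\|.\tag{3.2}$$
Put $E(L)=\int_{D_{L\varepsilon}}|\nabla\omega|^2$. Cutoffs with slope $2/\varepsilon$ give $\int_{D_{\varepsilon/2}}\omega^2\le C\varepsilon^{-1}$, and then $E(1)\le C\varepsilon^{-3}$.

We claim that on each band $\Sigma=\{\psi\in I\}$ with $|I|=\varepsilon$,
$$\|\tilde\omega\|_{L^2(\Sigma)}\le C\varepsilon\|\nabla\omega\|_{L^2(\Sigma)}.\tag{3.3}$$
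Choose $\rho\in C_c^\infty(I)$ with $\int\rho=1$ and $|\rho|+\varepsilon|\rho'|\le C/\varepsilon$. Let $f(x)=\int\rho\,\tilde\omega\,ds$, and let $\Phi$ be its primitive with mean zero. Testing the vorticity equation with $\rho(\psi)\Phi(x)$ gives
$$\|f\|_{L^2(\mathbb T)}^2=\nu\int_\Sigma\nabla\omega\cdot\nabla(\rho\Phi)\le C\varepsilon^{1/2}\|f\|_{L^2(\mathbb T)}\|\nabla\omega\|_{L^2(\Sigma)}.$$
Thus $\|f\|_{L^2(\Sigma)}\le C\varepsilon\|\nabla\omega\|_{L^2(\Sigma)}$. Poincaré's inequality in $s$ gives the same bound for $\tilde\omega-f$. This proves (3.3).

By (3.2) and (3.3), $E(L+1)\le C(E(L)-E(L+1))$. Hence $E(L)\le C\varepsilon^{-3}e^{-\mu L}$. Summing (3.3) over bands gives the required bound for $\tilde\omega$.

Let $\omega_*=\bar\omega((s_0+s_1)/2)$. If $s$ has distance $L\varepsilon\ge\varepsilon$ from $\{s_0,s_1\}$, the Cauchy–Schwarz inequality on successive bands gives
$$|\bar\omega(s)-\omega_*|\le C\sum_{k\ge0}\varepsilon^{1/2}E(L+k)^{1/2}\le C\varepsilon^{-1}e^{-\mu L/2}.$$
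Squaring and integrating completes the proof of (3.1). Finally, (3.1) and the first inequality of (3.2), with a fixed cutoff, bound $\omega_*$. ∎

## 4. Selection

When domains vary, we extend $\Psi$ and $P$ smoothly beyond $S$, and we regard functions on $S_j$ as functions of $x$.

**Proposition 2.** *Let a regular flow be the limit of viscous waves with $\tau_j\to\tau$. Then $\Delta\Psi$ is a constant $\omega_0$, and*
$$\tau=\omega_0-\frac{2\int_S\kappa Q^2\,d\ell}{\int_SQ\,d\ell}.\tag{4.1}$$
*For each $h>0$, $\mathbf u_j-\mathbf U\to0$ uniformly on $\Omega_{\eta_j}\cap\{y\ge h\}$. If $\eta_j\to\eta$ in $C^\infty$, then after adding constants to $p_j$,*
$$(p_j+2\nu_j\partial_\ell q_j)|_{S_j}\to P|_S\quad\text{in }C^\gamma(\mathbb T)\text{ for all }\gamma<1.\tag{4.2}$$

*Proof.* In this proof we add constants so that $\psi_j\to\Psi$ in $C^1_{\rm loc}(\Omega)$. Let $m_j=\psi_j|_{S_j}$. For any $0<s_0<s_1<m$ and large $j$, Lemma 1 applies between the streamlines $\psi_j=s_0,s_1$ that lie near those of $\Psi$. Since $\omega_j\to\Delta\Psi$ in distributions, $\Delta\Psi$ is a constant $\omega_0$, and $\omega_j\to\omega_0$ in $H^1_{\rm loc}$.

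*Bounds up to the surface.* Fix $0<s<m/4$. By Fubini's theorem and the one-dimensional Sobolev inequality, $|\omega_j-\omega_0|\le1$ on some streamline with level in $(s,2s)$. Let $D_j$ be the fluid region above it, and set
$$\Lambda_j=1+|m_j|+\sup_{D_j}|\omega_j|.$$
The maximum principle gives $|\psi_j|\le C\Lambda_j$ in $D_j$. The boundary $W^{2,4}$ estimate is uniform for $C^2$-bounded surfaces. It bounds $\psi_j$ in $C^{1,1/2}$ by $C\Lambda_j$ above the curve $\Psi=3s$.

Compare values on $S_j$ with values on the interior curve $y=\eta(x)-h$. For $j\ge j(h)$ this gives
$$|m_j|+\sup|q_j|\le C+Ch^{1/2}\Lambda_j.$$
The maximum principle for $\omega_j$ and (2.1) now give $\Lambda_j\le C+Ch^{1/2}\Lambda_j$. Taking $h$ small, we find that $\Lambda_j$ is bounded.

Thus the $\mathbf u_j$ are equicontinuous up to $S_j$. Since $s$ is arbitrary, the uniform convergence follows. Also $m_j\to m$, and $\|\omega_j-\omega_0\|_{L^k(D_j)}\to0$ for every $k<\infty$.

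*The formula.* Take a smooth $\chi$ that vanishes on $(-\infty,2s]$ and equals $1$ near $m$. Apply the divergence theorem to $\chi(\psi_j)(\omega_j-\omega_0)\nabla\psi_j$ and use (2.3):
$$\int_{S_j}(2\kappa_jq_j+\tau_j-\omega_0)\,q_j\,d\ell=\int_{D_j}(\omega_j-\omega_0)\big(\chi\omega_j+\chi'|\nabla\psi_j|^2\big)\to0.$$
We have $q_j\to Q$ and $\eta_j'\to\eta'$ uniformly, and $\kappa_j\to\kappa$ weakly-$*$ in $L^\infty$. This proves (4.1).

*The pressure.* Suppose $\eta_j\to\eta$ in $C^\infty$. The following convergences hold in fixed neighborhoods of the surface, for every $k<\infty$. The $W^{2,k}$ estimate gives $\mathbf u_j-\mathbf U\to0$ in $W^{1,k}$. Next,
$$\Delta\big(\nu_j(\omega_j-\omega_0)\big)=\operatorname{div}\big((\omega_j-\omega_0)\mathbf u_j\big),$$
and by (2.1) the boundary values of $\nu_j(\omega_j-\omega_0)$ are $O(\nu_j)$ in $W^{1-1/k,k}(S_j)$. Hence $\nu_j\omega_j\to0$ in $W^{1,k}$, and so $\nu_j\mathbf u_j\to0$ in $W^{2,k}$. The momentum equation then gives $\nabla(p_j-P)\to0$ in $L^k$. Morrey's inequality yields (4.2). ∎

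**Proof of Theorem B.** Bernoulli's law gives $Q^2=\text{const}-2g\eta-2\sigma\kappa$ on $S$. Moreover $\int_S\kappa\,d\ell=0$, and integration by parts gives $\int_S\kappa\eta\,d\ell=\int_S\theta\sin\theta\,d\ell$. Hence every Euler wave satisfies
$$2\int_S\kappa Q^2\,d\ell=-\mathcal R\int_SQ\,d\ell.\tag{4.3}$$
Insert this in (4.1). ∎

## 5. Periodic Prandtl layers

For an interval $I$ of length one we have the parabolic embedding
$$\|f\|_{C^{1/8}(\mathbb T\times I)}\le C\,\|(f,f_x,f_{zz})\|_{L^2(\mathbb T\times I)}.\tag{5.1}$$
It follows by extension in $z$ and Fourier series, because $\sum_{k,l}(1+|k|+|l|)^{1/4}(1+k^2+l^4)^{-1}<\infty$.

For a flow of constant vorticity, $Q_B$ is real-analytic, since $\Psi-\omega_0y^2/2$ extends harmonically across $B$.

**Lemma 3.** *Let $Q_B>0$ be real-analytic.*

*(a) Every Prandtl layer satisfies*
$$2\min Q_B^2-\max Q_B^2\le\hat u^2\le2\max Q_B^2.$$
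*If $\hat u\ge1/M$, then $\|\hat u\|_{C^{1/8}}$ is bounded in terms of $M$ and $\|Q_B\|_{C^1}$.*

*(b) There is at most one Prandtl layer $(c,W)$.*

*Proof.* (a) The maximum principle for $W\pm\epsilon z$, with $\epsilon\to0$, gives
$$c^2-\max Q_B^2\le W\le c^2-\min Q_B^2.$$
Letting $z\to\infty$ shows that $\min Q_B\le c\le\max Q_B$. The bounds for $\hat u$ follow.

Put $f=W-e^{-z}W(x,0)$. Then $f(x,0)=0$ and $\|f_x-\hat uf_{zz}\|\le C$. Since $\iint f_xf_{zz}=0$, testing with $f_{zz}$ bounds $f_{zz}$ in $L^2$, and then $f_x$. Now apply (5.1).

(b) The difference $Z=W_1-W_2$ of two layers is constant on $z=0$. It solves
$$\mathcal LZ:=Z_x-\hat u_1Z_{zz}-\vartheta Z=0,\qquad\vartheta=\frac{\partial_z^2W_2}{\hat u_1+\hat u_2},$$
and $\vartheta$ decays exponentially. Suppose $Z\not\equiv0$. By forward uniqueness and periodicity, $Z(x,\cdot)\not\equiv0$ for every $x$. Solutions of the analytic parabolic equation (1.3) are analytic in $z>0$ [Fr], so $Z(x,\cdot)$ vanishes on no interval.

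Put $\rho_\pm=1\pm e^{-\mu z}$. For small $\mu>0$ and large $z_0$,
$$\mathcal L\rho_->0,\qquad\mathcal L\sqrt z>0,\qquad\mathcal L\rho_+<0\qquad\text{on }z\ge z_0.$$

Let $N(x,z)$ be the number of sign changes of $Z(x,\cdot)$ on $(0,z)$. The sets $G_k=\{N\ge k\}$ are open. We use Sturm's theorem [Ma, An]: for a nontrivial solution of a linear parabolic equation on a bounded interval, which at each endpoint vanishes either identically or never, the number of sign changes is finite at positive times and nonincreasing. It gives:

(S) In an open rectangle where $Z\ne0$, the function $N$ is finite, independent of $z$, and nonincreasing in $x$.

By compactness, $N$ is bounded on $\{z\le z_0\}$. Also, if $k\ge1$ and $Z\neq0$ at a point $(x_*,z_*)\in\overline{G_k}$, then $z_*>0$ and all nearby points with $x<x_*$ lie in $G_k$.

*First, $N$ is bounded.* For large $k$ we have $G_k\subset\{z>z_0\}$. If such a $G_k$ were nonempty, $|Z|/\rho_-$ would attain a positive maximum on $\overline{G_k}$. By the last remark, this is a maximum over a backward half-neighborhood. That contradicts $\mathcal L\rho_->0$. From now on let $k=\max N$.

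*Second, $G_k$ meets every line $x=x_1$.* This is clear if $k=0$. Suppose $k\ge1$ and $G_k$ misses that line. Maximize $e^{-Ax}|Z|$, with $A>\sup|\vartheta|$, over the closure of $G_k\cap\{x_1<x<x_1+2\pi\}$. By (S), the maximum is not on $x=x_1$. So it is again a maximum over a backward half-neighborhood, contradicting $\mathcal Le^{Ax}>0$.

Thus for each $x_1$ there are $k+1$ points at which $Z(x_1,\cdot)$ alternates in sign. For $x$ near $x_1$, there is no sign change beyond the last of them. Since $\mathbb T$ is compact and connected, $Z$ has one sign for all large $z$, say $Z\ge0$.

By the strong maximum principle, $Z\ge a\rho_+$ on some circle $z=z_1>z_0$, with $a>0$. The comparison principle holds on $z\ge z_1$, because $\rho_-$ is a positive strict supersolution. It gives $Z\ge a\rho_+-\epsilon\sqrt z$ there for every $\epsilon>0$. This contradicts $Z\to0$. Hence $W_1=W_2$ and $c_1=c_2$. ∎

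## 6. Compactness in the bed layer

Fix $M>1$ and a set $\mathcal H$ of profiles, bounded in every $C^k$, with $\eta\ge d>0$. Let $\mathcal A$ be the class of viscous waves with $\eta\in\mathcal H$ and
$$u\ge\frac1M,\qquad|\mathbf u|\le M,\qquad|\tau|\le M,\qquad\sup_{|X-X'|\le r\varepsilon}|\mathbf u(X)-\mathbf u(X')|\le\delta.\tag{6.1}$$

**Proposition 4.** *There is $\delta=\delta(M,\mathcal H)>0$ such that the following holds for every $r>0$. Any sequence in $\mathcal A$ with $\nu_j\to0$ has a subsequence along which $\eta_j\to\eta$ in $C^\infty$, $\tau_j$ converges, $c_j\to c$, and (1.5) holds. Here $(\eta,\Psi)$ is a regular flow of constant vorticity, and $(c,W)$ is a Prandtl layer over its $Q_B$ with $\hat u\ge1/M$.*

*Proof.* We drop the index $j$. Until the end of Step 2, constants depend only on $M$ and $\mathcal H$.

**Step 1: the outer flow.** Apply Lemma 1 with $D=\overline\Omega$. Let $\Delta\Psi_*=\omega_*$ with $\Psi_*=\psi$ on $\partial\Omega$. This flow is bounded in every $C^k$. Denote its velocity by $\mathbf U_*=(U_*,V_*)$ and its pressure by $P_*$. Put
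$$\phi=\psi-\Psi_*,\qquad\mathbf w=\mathbf u-\mathbf U_*,\qquad\tilde p=p-P_*.$$
We have $|\nabla\phi|\le C$, and so $|\phi|\le C\operatorname{dist}(\cdot,\partial\Omega)$. Test $\Delta\phi=\omega-\omega_*$ with $\chi\phi$, where $\chi=0$ off $D_\varepsilon$, $\chi=1$ on $D_{2\varepsilon}$, and $|\nabla\chi|\le C/\varepsilon$. By (3.1),
$$\|\mathbf w\|_{L^2(\Omega)}^2\le C\varepsilon+\int_{D_\varepsilon}|\phi||\omega-\omega_*|\le C\varepsilon+C\sum_{k\ge1}k\varepsilon\,e^{-\mu k/2}\le C\varepsilon.\tag{6.2}$$
Since $U_*$ is uniformly Lipschitz, it follows that $U_*\ge1/(2M)$ for small $\varepsilon$.

By (3.1), (6.2) and interior regularity, $\|\mathbf w\|_{H^2}=O(\varepsilon^{1/2})$ at any fixed distance from $\partial\Omega$. Pass to a subsequence along which $\eta$, $\Psi_*$, $c$ and $\tau$ converge. Then $\mathbf u$ converges locally uniformly to the velocity of a regular flow of constant vorticity. By Proposition 2, the convergence is uniform away from the bed.

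**Step 2: the main estimate.** Choose $y_0\in(d/3,d/2)$ such that
$$\int_{\mathbb T}\big(|\mathbf w|^2+|\nabla\mathbf w|^2+|\nabla^2\mathbf w|^2\big)(x,y_0)\,dx\le C\varepsilon.\tag{6.3}$$
In this step, norms are taken over $R=\mathbb T\times(0,y_0)$. Put $b=v/u$, $b_*=V_*/U_*$ and $\beta=b-b_*$. Then $|\beta|\le C|\mathbf w|$, and $\beta=0$ on $B$. By (2.4) and $\Delta\mathbf U_*=0$,
$$\nu\Delta\mathbf w-\nabla\tilde p=\mathbf f:=u^2\nabla^\perp\beta+(u^2-U_*^2)\nabla^\perp b_*.\tag{6.4}$$

Define $K=1+\varepsilon^{-1/2}\|\nabla\beta\|$. By (6.2), $\|\mathbf f\|\le CK\varepsilon^{1/2}$. The boundary values of $\mathbf w$ are bounded in $H^{3/2}(\partial R)$. The $H^2$ estimate for the Stokes system, and interpolation with (6.2), give
$$\|\nabla\tilde p\|\le CK\varepsilon^{1/2},\qquad\|\mathbf u\|_{H^2}\le CK\varepsilon^{-3/2},\qquad\|\nabla\mathbf u\|^2\le CK\varepsilon^{-1}.\tag{6.5}$$
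Tile $R$ by rectangles with sides between $r\varepsilon/4$ and $r\varepsilon/2$. On each, $\mathbf u$ oscillates by at most $\delta$. Apply the Gagliardo–Nirenberg inequality to $\mathbf u$ minus its mean on each rectangle, and sum:
$$\|\nabla\mathbf u\|_{L^4}^2\le C\delta\big(\|\nabla^2\mathbf u\|+(r\varepsilon)^{-1}\|\nabla\mathbf u\|\big)\le C\delta\,\varepsilon^{-3/2}\big(K+r^{-1}K^{1/2}\big).\tag{6.6}$$

Now test (6.4) with $\nabla^\perp\beta$:
$$
\begin{aligned}
\int_Ru^2|\nabla\beta|^2={}&-\int_R(u^2-U_*^2)\nabla b_*\cdot\nabla\beta+\int_{y=y_0}\tilde p_x\,\beta\,dx\\
&+\nu\int_R\nabla\omega\cdot\nabla b_*-\nu\int_R\nabla\omega\cdot\nabla b.
\end{aligned}\tag{6.7}
$$
The first term is at most $C\varepsilon K$ by (6.2). The second is at most $C\varepsilon$, by (6.3) and equation (6.4) on $y=y_0$. For the third, integration by parts, the trace inequality and (6.5) give the bound
$$C\nu\|\omega\|^{1/2}\|\omega\|_{H^1}^{1/2}\le C\varepsilon K.$$

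In the last term the highest derivatives cancel. By (2.4),
$$\Delta b=-u^{-2}\,\mathbf u\cdot\nabla\omega-2u^{-1}\nabla u\cdot\nabla b,\qquad\mathbf u\cdot\nabla(u^{-2})=2b_y/u.$$
On $B$ we have $v=0$ and $b_y=-u_x/u=0$. Two integrations by parts therefore give
$$-\int_R\nabla\omega\cdot\nabla b=\int_R\frac\omega u\big(\omega b_y-2\nabla u\cdot\nabla b\big)-\int_{y=y_0}\Big(\omega b_y+\frac{v\omega^2}{2u^2}\Big)dx.$$
The boundary integral is bounded, by (6.3). Since $|\nabla b|\le|\nabla\beta|+C$, the last term of (6.7) is at most
$$C\nu\big(\|\nabla\beta\|\,\|\nabla\mathbf u\|_{L^4}^2+\|\nabla\mathbf u\|^2+1\big).$$
Using (6.5) and (6.6) and dividing by $\varepsilon$, we obtain
$$(K-1)^2\le C_1\big(K+\delta K^2+\delta r^{-1}K^{3/2}\big),\qquad C_1=C_1(M,\mathcal H).$$
Fix $\delta=1/(2C_1)$. Then $K\le C(r)$. From now on constants may depend on $r$. Morrey's inequality, interpolation and (6.6) also give
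$$\|\beta\|_{L^\infty}\le C\|\nabla\beta\|_{L^{12/5}}\le C\|\nabla\beta\|^{2/3}\|\nabla\beta\|_{L^4}^{1/3}\le C\varepsilon^{1/12}.\tag{6.8}$$

**Step 3: layer variables.** Let $s_1=d/(3M)$, so that $\{\psi<s_1\}\subset R$. Regard $W^\varepsilon=u^2-U_*^2$ as a function of $x$ and $z=\psi/\varepsilon\in(0,s_1/\varepsilon)$. Then $dx\,dz=\varepsilon^{-1}u\,dx\,dy$. The derivatives in the new variables $x$ and $z$ correspond to $\partial_x+b\partial_y$ and $\varepsilon u^{-1}\partial_y$. With $f_1$ the first component of $\mathbf f$, we find
$$\tfrac12W^\varepsilon_x=f_1-\beta U_*\partial_yU_*,\qquad\tfrac12W_z^\varepsilon=\varepsilon u_y+O(\varepsilon),\qquad\tfrac12uW^\varepsilon_{zz}=\nu u_{yy}+O\big(\nu(1+|u_y|)\big).\tag{6.9}$$
By (6.2) and (6.5), the functions $W^\varepsilon,W^\varepsilon_x,W^\varepsilon_{zz}$ are bounded in $L^2(dx\,dz)$. By (5.1), $W^\varepsilon$ is bounded in $C^{1/8}$. Along a subsequence it converges locally uniformly to some $W\in L^2$. Then $u\to\hat u=(Q_B^2+W)^{1/2}\ge1/M$ locally uniformly in $(x,z)$, and $W(x,0)=c^2-Q_B^2$.

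For large $z$, use the identity $(1+b^2)u_y=\omega+u(b_x-bb_y)$. It gives $|W_z^\varepsilon|\le C\varepsilon(|\omega-\omega_*|+|\nabla\beta|+1)$. By (3.1),
$$\|W_z^\varepsilon\|_{L^2(z>L)}^2\le C(e^{-\mu L}+\varepsilon).$$
Together with the $L^2$ bound, the one-dimensional Sobolev inequality gives, for fixed $L\ge1$,
$$\limsup_{\varepsilon\to0}\ \sup_{z>L}\|W^\varepsilon(\cdot,z)\|_{L^2(\mathbb T)}^2\le Ce^{-\mu L/2}.\tag{6.10}$$
By the Hölder bound, $W^\varepsilon$ is therefore uniformly small on $z>L$ when $L$ is large and $\varepsilon$ is small.

We have $u=(U_*^2+W^\varepsilon)^{1/2}$ and $v=u(b_*+\beta)$. On $z>L$, both $\mathbf u-\mathbf U$ and $\hat u-Q_B$ are thus small, by (6.8). On $z\le L$ we have $y=O(\varepsilon)$, so $\mathbf U\to(Q_B,0)$ and $\mathbf u\to(\hat u,0)$ uniformly. With Step 1, this proves (1.5).

**Step 4: the limit equation.** By (6.4) and (6.9),
$$\tfrac12\big(W_x^\varepsilon-uW_{zz}^\varepsilon\big)=(\nu u_{xx}-\tilde p_x)+O\big(|\beta|+\nu+\nu|u_y|\big),$$
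where the derivatives on the right are Cartesian. The last term tends to zero in $L^2_{\rm loc}(dx\,dz)$.

As a function of $x$ and $Y=y/\varepsilon$, the term $\nu u_{xx}-\tilde p_x$ is bounded in $L^2(dx\,dY)$ by (6.5). It tends to zero in distributions. Indeed $\nu u\to0$ uniformly, and, normalizing $\tilde p$ to have mean zero on $R$, the trace inequality gives $\sup_y\|\tilde p(\cdot,y)\|_{L^2(\mathbb T)}\le C\varepsilon^{1/2}$. So it tends to zero weakly in $L^2(dx\,dY)$.

The maps $z\mapsto Y=\int_0^zdz'/u$ and their inverses converge locally uniformly, and $dz=u\,dY$. Thus for any test function $\zeta(x,z)$, the functions $u\zeta$ converge strongly in $L^2(dx\,dY)$. It follows that $\iint\zeta\,(\nu u_{xx}-\tilde p_x)\,dx\,dz\to0$.

Hence $W_x=\hat uW_{zz}$. Since $\hat u$ is Hölder continuous and bounded below, Schauder theory shows that $W$ is smooth with bounded derivatives. By (6.10) and interpolation, $W$ and its derivatives decay exponentially. ∎

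## 7. Construction of the viscous waves

Let $(\eta,\Psi)$ be a regular flow of constant vorticity $\omega_0$. Let $\Delta\Xi=1$ in $\Omega$, with $\Xi=0$ on $\partial\Omega$. By Hopf's lemma, $\partial_{\mathbf n}\Xi>0$ on $S$. The flows of constant vorticity with the same domain and flux are $\Psi+a\Xi$. For small $a$, formula (4.1) assigns to them the stress
$$\mathcal T(a)=\omega_0+a-\frac{2\int_S\kappa\,(Q+a\,\partial_{\mathbf n}\Xi)^2\,d\ell}{\int_S(Q+a\,\partial_{\mathbf n}\Xi)\,d\ell}.$$

**Proposition 5.** *Assume (1.4). For all small $\nu$ there are viscous waves with profile $\eta$, lying in a fixed class $\mathcal A$ as in Proposition 4, such that $\mathbf u_\nu\to\mathbf U$ locally uniformly and $\tau_\nu\to\mathcal T(0)$. If $\mathcal T'(0)\ne0$, one can take $\tau_\nu=\mathcal T(0)$.*

*Proof.* **Step 1: deformation to a uniform flow.** Let $d=\min\eta$. For $0\le t\le1$ put
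$$\Psi_t=(1-t)\Psi+ty,\qquad m_t=(1-t)m+td.$$
Then $\partial_y\Psi_t>0$ and $\Psi_t(x,d)\le m_t\le\Psi_t(x,\eta(x))$. So the level set $\Psi_t=m_t$ is a graph $S_t=\{y=\eta_t(x)\}$, smooth in $(t,x)$, with $d\le\eta_t\le\eta$. Each $(\eta_t,\Psi_t)$ is a regular flow of constant vorticity. Its bed speed $Q_{B,t}=(1-t)Q_B+t$ satisfies (1.4). Define $\Xi_t$ and $\mathcal T_t$ accordingly. At $t=1$ we have $\eta_1=d$, $\Psi_1=y$ and $\mathcal T_1(a)=a$.

Let $\mathcal H=\{\eta_t\}$. Choose $M$ so that, for all $t$,
$$U_t>\frac1M,\qquad|\mathbf U_t|<M,\qquad|\mathcal T_t(0)|<M,$$
$$2\min Q_{B,t}^2-\max Q_{B,t}^2>\frac1{M^2},\qquad2\max Q_{B,t}^2<M^2.\tag{7.1}$$
Take $\delta$ from Proposition 4. Let $C_P$ be the Hölder bound of Lemma 3(a), which is uniform in $t$. Choose $r$ with $C_P(Mr)^{1/8}\le\delta/2$. This fixes $\mathcal A$.

**Step 2: a fixed point problem.** We treat $c$ and $\tau$ as unknowns and add two scalar equations. Put
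$$a_t(\psi)=\frac{\int_{S_t}\partial_{\mathbf n}(\psi-\Psi_t)\,d\ell}{\int_{S_t}\partial_{\mathbf n}\Xi_t\,d\ell}.$$
Let $\alpha_0=1/\mathcal T_0'(0)$ if $\mathcal T_0'(0)\ne0$, and $\alpha_0=0$ otherwise. Let $\alpha_t=(1-t)\alpha_0+t$, and define
$$J_t(\tau,a)=\alpha_t\big(\tau-\mathcal T_t(0)\big)+\big(1-\alpha_t\mathcal T_t'(0)\big)a.$$
Then $J_t(\mathcal T_t(a),a)=a+O(a^2)$ uniformly in $t$. Fix a small $a_0>0$ such that $a=0$ is the only zero of this function in $[-a_0,a_0]$.

Given $(\psi,c,\tau)\in C^3(\overline{\Omega}_{\eta_t})\times\mathbb R^2$, with $\mathbf u=(\psi_y,-\psi_x)$, solve
$$
\begin{cases}
\nu\Delta^2\tilde\psi=\mathbf u\cdot\nabla\Delta\psi&\text{in }\Omega_{\eta_t},\\
\tilde\psi=0,\quad\tilde\psi_y=c&\text{on }B,\\
\tilde\psi=m_t,\quad\Delta\tilde\psi=2\kappa\,\partial_{\mathbf n}\psi+\tau&\text{on }S_t.
\end{cases}
$$
The form $\int|\Delta\phi|^2$ is coercive on $\{\phi\in H^2\cap H_0^1:\phi_y|_B=0\}$. So this problem has a unique solution, which lies in $W^{4,4}$. Set
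$$\mathcal K_t(\psi,c,\tau)=\Big(\tilde\psi,\ \ c-\int_B\partial_y\Delta\psi\,dx,\ \ \tau-J_t(\tau,a_t(\psi))\Big).$$
After rescaling $y$ by $\eta_t(x)$, this is a compact homotopy on a fixed Banach space, since $W^{4,4}\Subset C^3$.

At a fixed point, $\psi$ is smooth and $\nu\Delta\mathbf u-\mathbf u\cdot\nabla\mathbf u$ is curl free. Its circulation along $B$ is $\nu\int_B\omega_y\,dx=0$. So it is the gradient of a periodic $p$. Defining $\varphi$ by (2.1), we obtain a viscous wave.

If a fixed point satisfies (6.1), the elliptic estimate and interpolation give
$$\|\psi\|_{W^{4,4}}\le C+C\nu^{-1}\|\psi\|_{W^{3,4}}\le C+C\nu^{-1}\|\psi\|_{W^{4,4}}^{2/3}.$$
Hence $\|\psi\|_{C^3}+|c|\le C\nu^{-3}$.

Let $\mathcal O_\nu$ be the bounded open set of $(t,\psi,c,\tau)$ for which the four inequalities (6.1) are strict, $|a_t(\psi)|<a_0$, and $\|\psi\|_{C^3}+|c|<\nu^{-4}$.

**Step 3: there are no fixed points on $\partial\mathcal O_\nu$ for small $\nu$.** Take fixed points in $\overline{\mathcal O}_{\nu_j}$ with $\nu_j\to0$ and $t_j\to t$. Apply Proposition 4. The limit flow has domain $\Omega_{\eta_t}$ and flux $m_t$, so it equals $\Psi_t+a\Xi_t$ for some $a$.

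By Proposition 2, $a_{t_j}(\psi_j)\to a$ and $\tau_j\to\mathcal T_t(a)$. Thus $|a|\le a_0$ and $J_t(\mathcal T_t(a),a)=0$, which forces $a=0$. So (1.5) holds with $\mathbf U_t$ and a Prandtl layer over $Q_{B,t}$.

For large $L$ and then large $j$, the velocity is therefore close to $\mathbf U_t$ where $\psi_j\ge L\varepsilon_j$, and close to $(\hat u,0)$ elsewhere. By Lemma 3(a) and the choice of $M$, the first three inequalities in (6.1) are strict for large $j$. By (1.5), the oscillation in (6.1) is at most
$$C_P(Mr)^{1/8}+o(1)<\delta.$$
The remaining two conditions are also strict for large $j$. So these fixed points lie in $\mathcal O_{\nu_j}$, which proves the claim.

**Step 4: the degree.** At $t=1$ the equation $J_1=0$ says $\tau=0$. The channel is flat and its top is stress free. Testing the momentum equation with $\mathbf u-ce_1$ gives $\nabla\mathbf u=0$. The flux condition gives $c=1$. So $(y,1,0)$ is the only fixed point, and it lies in $\mathcal O_\nu$.

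An element of the kernel of $I-D\mathcal K_1$ at this point gives a periodic solution of $\partial_x\dot{\mathbf u}+\nabla\dot p=\nu\Delta\dot{\mathbf u}$. It equals $\dot ce_1$ on $B$, is tangential and stress free on top, and has zero flux. The same test shows that it vanishes. So the fixed point has index $\pm1$.

By homotopy invariance of the Leray–Schauder degree [LS], $\mathcal K_0$ has a fixed point in $\mathcal O_\nu$ for all small $\nu$. Step 3, with $t_j=0$, gives the stated convergence. If $\mathcal T'(0)\ne0$, the equation $J_0=0$ says exactly that $\tau_\nu=\mathcal T(0)$. ∎

**Remark.** The class $\mathcal A$ was fixed in Step 1. It depends only on $C^k$ bounds for the flow, lower bounds for $\eta$ and $U$, and the margin in (1.4). It does not depend on $\mathcal T'(0)$.

## 8. Proofs of Theorems C and A

**Proof of Theorem C.** By (4.3), $\mathcal T(0)=\omega_0+\mathcal R=\tau$. Take the waves of Proposition 5. By Proposition 4, every sequence $\nu\to0$ has a subsequence along which (1.5) holds and $c_\nu\to c$, for some Prandtl layer $(c,W)$. The layer is unique by Lemma 3(b), so the whole family converges. Since $P=g\eta+\sigma\kappa$ on $S$, (2.1) and (4.2) give $\varphi_\nu\to0$ in $C^\gamma$.

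This argument applies to any family in a fixed class $\mathcal A$ whose limit is the given wave.

*The pressure-driven case.* Let $\tau=0$. If $\mathcal T'(0)\ne0$, Proposition 5 gives $\tau_\nu=0$. Suppose $\mathcal T'(0)=0$. Then $\eta$ is not constant. The function
$$f(a)=\mathcal T(a)\int_S(Q+a\,\partial_{\mathbf n}\Xi)\,d\ell$$
is a polynomial of degree at most two, so $f(a)=f_2a^2$. It equals the left side of (2.6) for the flow $\Psi+a\Xi$.

At $a=-\omega_0$ this flow is irrotational. It is not uniform, because the surface is not flat. So (2.6) gives $f(-\omega_0)>0$. Hence $f_2>0$ and $\omega_0\ne0$. Then $f(0)=0$ and (2.6) show that $\mathbb D\mathbf U\not\equiv0$. By analyticity, $\mathbb D\mathbf U$ vanishes on no open set.

Now lower the surface to the streamline $\Psi=m-h$, and let $\Xi^h$ and $f^h$ be the corresponding objects. On the right side of (2.6), the first term strictly decreases and the second is unchanged. Thus $f^h(0)<0$. Since $f^h\to f_2a^2$ as $h\to0$, the polynomial $f^h$ has a simple real root $a_h\to0$.

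For small $h$, the flows $\Psi+a_h\Xi^h$ are regular, satisfy (1.4), and converge smoothly to $\Psi$. By Proposition 5, each is a limit of pressure-driven waves, defined for all small $\nu$. By the Remark, these lie in a class $\mathcal A$ independent of $h$. Letting $h=h(\nu)\to0$ slowly gives the required family.

*The depth condition.* Let $\omega_0\le0$ and $\min\eta\ge\pi$. The function $H=U-\omega_0y$ is positive and harmonic in $\mathbb T\times(0,\pi)$, and $H_y=-\Psi_{xx}=0$ on $B$. Hence $Q_B=k*H(\cdot,\pi)$, where
$$k(x)=\frac1{2\pi}\sum_{n\in\mathbb Z}\frac{e^{inx}}{\cosh n\pi}=\frac{\mathsf K}{\pi^2}\operatorname{dn}\Big(\frac{\mathsf Kx}\pi\Big).$$
This is the Fourier series of Jacobi's function $\operatorname{dn}$ with nome $e^{-\pi}$, that is, with modulus $1/\sqrt2$ [DL, (22.11.3)]. Here $\mathsf K$ is the complete elliptic integral. For this modulus, $\operatorname{dn}$ ranges over $[1/\sqrt2,1]$, so $\max k=\sqrt2\min k$. As $H(\cdot,\pi)$ is positive and continuous,
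$$\min k\int_{\mathbb T}H(x,\pi)\,dx<Q_B<\max k\int_{\mathbb T}H(x,\pi)\,dx.$$
This gives (1.4). ∎

**Proof of Theorem A.** Necessity is Theorem B with $\tau=0$. Conversely, if $\omega_0=-\mathcal R\le0$ and $\min\eta\ge\pi$, Theorem C applies with $\tau=0$. ∎

## 9. Proof of Theorem D

We fix the flux $m=d$ and treat gravity as an unknown $\lambda>0$. Multiplying the velocity by $\sqrt{g/\lambda}$ restores gravity $g$. This preserves both $F$ and the relation $\omega_0=-\mathcal R$. We use a positive eigenfunction, in the spirit of Krasovskii [Kr].

**Step 1: a fixed point formulation.** For $(\eta,\omega_0)\in C^{2,1/2}_{\rm even}(\mathbb T)\times\mathbb R$ with $\eta>0$, let $\Delta\Psi=\omega_0$, $\Psi|_B=0$ and $\Psi|_S=d$. Let $\mathcal U$ be the open set of pairs for which $U>0$ in $\overline\Omega$. On $\mathcal U$ define
$$\lambda=\min\frac{\int_\Omega U^2|\nabla\xi|^2}{\int_{\mathbb T}\xi(x,\eta(x))^2\,dx},\tag{9.1}$$
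where $\xi\in H^1(\Omega)$ is odd in $x$ and vanishes on $B$. A minimizer solves
$$\operatorname{div}(U^2\nabla\xi)=0\ \text{ in }\Omega,\qquad U^2\nabla\xi\cdot(-\eta',1)=\lambda\xi\ \text{ on }S.\tag{9.2}$$
Replacing $\xi$ by $|\xi|$ on $0<x<\pi$ and extending oddly preserves the quotient. By the strong maximum principle, a minimizer has one sign there, and so it is unique up to a factor. Normalize it by $\int_0^\pi\xi(x,\eta(x))\,dx=1$. For $h\ge0$ put
$$\mathcal F_h(\eta,\omega_0)=\Big(d+h\int_x^\pi\xi(x',\eta(x'))\,dx',\ \ -\frac{4\lambda\int_S\theta\sin\theta\,d\ell}{\int_SQ\,d\ell}\Big).$$
By Schauder theory, $\xi$ is locally bounded in $C^{2,1/2}$, so the first component gains a derivative. Together with uniqueness of $\xi$, this shows that $\mathcal F$ is continuous and locally compact on $[0,\infty)\times\mathcal U$, and that its fixed points are smooth.

At a fixed point, $b=V/U$ equals $\eta'=-h\xi$ on $S$ and vanishes on $B$. By (2.4) it solves the same equation as $\xi$, so $b=-h\xi$. By (2.4) and (9.2),
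$$\frac d{dx}P(x,\eta(x))=U^2\nabla b\cdot(-\eta',1)=\lambda\eta'.$$
So the fixed point is an Euler wave with gravity $\lambda$ and vorticity $-\mathcal R$. Its profile is nonincreasing on $[0,\pi]$, with $\eta(\pi)=d$ and $\eta(0)=d+h$.

For $h=0$ the only fixed point is $(d,0)$. There $\xi$ is a multiple of $\sin x\sinh y$, so $\lambda=\coth d$ and $F=\tanh d$. Scaling the second component of $\mathcal F_0$ to zero shows that this point has index one. Let $\mathcal C$ be its connected component in the set of fixed points in $[0,\infty)\times\mathcal U$. By the Leray–Schauder continuation principle [LS], a compact component has total index zero at $h=0$. Hence $\mathcal C$ is not compact.

**Step 2: the minimum of $U$ is at the crest.** Let $h>0$, so that $\omega_0<0$. We use a maximum principle for the pressure, as in [CS, Va]. Let $\Pi=P-\lambda y$, which vanishes on $S$. Since $\nabla P=(\omega_0I-\nabla^2\Psi)\nabla\Psi$, (2.5) and the Cayley–Hamilton theorem give
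$$\tfrac12|\mathbf U|^2\Delta\Pi=\nabla P\cdot(\omega_0\nabla\Psi-\nabla P)=\lambda(\omega_0U-\lambda)+O(|\nabla\Pi|).$$
The first term on the right is negative, so $\Pi$ has no interior minimum. It has no minimum on $B$, where $\Pi_y=-\lambda$. Hence $\Pi\ge0$, and $\Pi_y\le0$ on $S$. For $0<x<\pi$ it follows that
$$U\frac d{dx}U(x,\eta(x))=-\Pi_x=\eta'\,\Pi_y\ge0.$$
Thus $U\ge Q_c:=U(0,\eta(0))$ on $S$. Since $U$ is harmonic and $U_y=\omega_0<0$ on $B$, we get $\min U=Q_c$. In particular $F=Q_c^2/\lambda$.

**Step 3: $\inf_{\mathcal C}F=0$.** Suppose instead that $F\ge F_0>0$ on $\mathcal C$. Bernoulli's law reads
$$U^2(1+\eta'^2)=Q_c^2+2\lambda(\eta(0)-\eta)\qquad\text{on }S.$$
Since $U\ge Q_c$, it gives $\eta'^2\le2(\eta(0)-\eta)/F$. Integrating, we find $h\le\pi^2/(2F_0)$ and $|\eta'|\le\pi/F_0$. Consequently $Q\le CQ_c$, and $|\omega_0|\le C\lambda/Q_c\le CQ_c$.

The harmonic functions $V$ and $U-\omega_0y$ satisfy homogeneous Dirichlet and Neumann conditions on $B$, respectively. The maximum principle gives $|\mathbf U|\le CQ_c$. From $\int_0^dU(\pi,y)\,dy=d$ we get $Q_c\le1\le CQ_c$. Hence, uniformly on $\mathcal C$,
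$$U\ge1/C,\qquad|\mathbf U|+|\omega_0|+\lambda+h\le C.$$

So $b$ is a bounded solution of the uniformly elliptic problem (9.2) in a uniformly Lipschitz domain. The De Giorgi–Nash–Moser estimate bounds $b$ in $C^\gamma$ for some $\gamma>0$. This bounds $\eta$, and then $\Psi$, in $C^{1,\gamma}$. Schauder estimates for (9.2) now bound $b$ in $C^{1,\gamma}$ and $\eta$ in $C^{2,\gamma}$. Repeating the argument bounds $\eta$ in $C^{3,\gamma}$.

Since $\eta\ge d$ and $U\ge1/C$, all limit points lie in $\mathcal U$. Thus $\mathcal C$ is compact, a contradiction.

By connectedness, $F$ takes every value in $(0,\tanh d)$, necessarily with $h>0$. Finally, if $\max|\mathbf U|\le AQ_c$, then $|\eta'|\le A$. The test function $y\sin x/\eta(x)$ in (9.1) then gives $\lambda\le C(A,d)Q_c^2$. So $F\to0$ forces $\min U/\max|\mathbf U|\to0$. ∎
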